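# Constant-Factor Approximation for Wireless Scheduling and Weighted Capacity in Every Metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give deterministic polynomial-time constant-factor approximation algorithms for link scheduling and for weighted capacity in the SINR model. They work for uniform power and for arbitrary power control, in every metric space and for every path-loss exponent. The best previous ratios were $O(\log n)$ in general, and $O(\log^*\Delta)$ for power control in the plane and similar metrics. We also prove that the greedy algorithm of Halldórsson and Wattenhofer is a constant-factor approximation for scheduling, a claim made in 2009 and later withdrawn. As an application, we obtain a learning algorithm that is constant-competitive with the best fixed feasible set, whatever fraction of the time a jammer blocks each link.

## 1. Problems and results

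A *link* $v$ has a sender $s_v$ and a receiver $r_v$ in a metric space, and length $l_v=d(s_v,r_v)>0$. Fix constants $\alpha>0$ and $\beta\ge1$. The input is a set $V$ of $n$ links and a noise level $N\ge0$. The SINR condition for $S\subseteq V$ with powers $P_v>0$ is

$$\frac{P_v}{l_v^\alpha}\ \ge\ \beta\Big(N+\sum_{u\in S\setminus\{v\}}\frac{P_u}{d(s_u,r_v)^\alpha}\Big)\qquad\text{for all }v\in S.\tag{1}$$

Under *uniform power*, $S$ is *feasible* if (1) holds with all $P_v=1$. Under *power control*, $S$ is feasible if (1) holds for some powers, which the algorithm must supply. We assume that single links are feasible. For running times, the numbers $d(x,y)^\alpha$, $\beta$ and $N$ are given as rationals.

- **Scheduling:** partition $V$ into the fewest feasible sets.
- **Weighted capacity:** given link weights, find a feasible set of maximum weight.

### Previous work

Our starting point is the paper of Dams, Hoefer and Kesselheim [DHK13] on maximizing the number of successful transmissions under jamming. Their guarantee concerns *unweighted* capacity. It does not ensure that every link is served, and it loses a factor $1/\delta$ against a jammer that leaves each link a $\delta$-fraction of the time. Serving every link is the scheduling problem. Choosing links that are jammed at different rates is the weighted capacity problem.

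Unweighted capacity has constant-factor approximations for uniform power [GHW14, HM11] and for power control [K11, K12]. Scheduling, posed in [MWZ06], is NP-hard [GOW07]. The table gives the best ratios we know of for both scheduling and weighted capacity. Here $\Delta$ is the ratio of the longest to the shortest link length. A *fading* metric has doubling dimension below $\alpha$, as the plane does when $\alpha>2$.

| Setting | Previous ratio | This paper |
|---|---|---|
| Uniform power, fading metrics | $O(\log n)$ [GHW14], $O(\log\Delta)$ [GOW07] | $O(1)$ |
| Uniform power, all metrics | $O(\log n)$, via [HM11] | $O(1)$ |
| Power control, fading metrics | $O(\log n)$ [K11], $O(\log^*\Delta)$ [HT15a] | $O(1)$ |
| Power control, all metrics | $O(\log n)$, via [K12] | $O(1)$ |

Constant ratios were known for the linear power assignment $P_v\propto l_v^\alpha$ [T11, HM12]. A constant ratio for uniform-power scheduling was claimed in [HW09] and withdrawn in [GHW14].

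Halldórsson and Tonoyan [HT15a] report that improving the ratio for scheduling has often been cited as "perhaps the most fundamental open problem in the field". They also show that conflict graphs defined by pairwise geometry cannot beat $\log^*\Delta$.

### New results

**Theorem 1.** For uniform power and for power control, in every metric space, scheduling and weighted capacity have deterministic polynomial-time $O(1)$-approximation algorithms. The ratios depend only on $\alpha$ and $\beta$.

We derive this from an approximate min–max theorem. Write $w(S)=\sum_{v\in S}w(v)$. A *certificate* is a vector $w\ge0$ with $w(\sigma)\le1$ for every feasible $\sigma$. It shows that every schedule, even a fractional one, has length at least $w(V)$.

**Theorem 2.** There is an integer $C=C(\alpha,\beta)$ such that, in either power regime, a polynomial-time algorithm given $V$ and an integer $T\ge1$ returns either

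- (a) a partition of $V$ into at most $CT$ feasible sets, or
- (b) a certificate $w$ with $w(V)\ge T$.

The input may contain identical copies of a link. No set in (a) contains two such copies.

For jamming, consider a central scheduler that activates a feasible set $S_t$ in each step $t=1,\dots,\tau$. A jammer blocks an arbitrary set $J_t$ of links. This set may depend on the past, but not on the scheduler's current random choice. The scheduler observes only $S_t\setminus J_t$.

**Theorem 3.** In either power regime, a randomized polynomial-time scheduler achieves, for every feasible $\sigma$,

$$\mathbb E\sum_t|S_t\setminus J_t|\ \ge\ \frac1{3C}\,\mathbb E\sum_t|\sigma\setminus J_t|-O(n^{3/2}\sqrt\tau).$$

This needs no bound on the amount of jamming. It does not subsume [DHK13], whose algorithm is distributed and is compared with a per-step optimum.

**Notation.** For a matrix $H$, let $H(v,S)=\sum_{u\in S}H(v,u)$, and let $H_S$ be the principal submatrix on $S$. The norm $\|\cdot\|$ is Euclidean or spectral. We fix a linear order $<$ on the links by nondecreasing length.

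## 2. A splitting lemma

Existence statements like the following are known [BHKW88, BH15]. We use the known Perron-vector argument, with a resolvent in place of the Perron vector to get polynomial time.

**Lemma 4.** Let $H\ge0$ be an $n\times n$ matrix with zero diagonal and row sums at most $b>0$. For any integer $k\geq 1$, one can partition the indices in polynomial time into $k$ classes such that $H(v,S)\le4b/k$ for each class $S$ and each $v\in S$.

*Proof.* We may assume $k\le n$. Let $p^{\mathsf T}=\mathbf 1^{\mathsf T}(I-H/(2b))^{-1}$. The Neumann series gives $p_v\ge1$, $\sum_vp_v\le2n$ and $p^{\mathsf T}H\le2b\,p^{\mathsf T}$.

Give the edge $\{u,v\}$ weight $p_uH(u,v)+p_vH(v,u)$. The weight at $v$ is at most $3bp_v$, and the total weight is at most $2nb$.

Start with any partition. While some $v$ has weight more than $4bp_v/k$ to its own class, move it to a class to which it has weight at most $3bp_v/k$. Each move reduces the weight inside classes by at least $b/k$, so there are at most $2nk$ moves. At the end, $p_vH(v,S)\le4bp_v/k$. ∎

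## 3. Uniform power

The algorithm repeatedly removes a *layer*: a nearly feasible set that interferes substantially with every remaining link. These two properties parallel "successful" and "blocking" in [DHK13]. The usual analysis treats each layer separately and loses a factor $\log n$. We build a single certificate that gains a constant from every layer.

### 3.1 Smoothed interference

A link with $\beta Nl_v^\alpha=1$ can only be scheduled alone. If there are at least $T$ such links, their indicator vector is outcome (b). Otherwise, give each its own slot and remove it.

For the remaining links put $R_v=(1/(\beta l_v^\alpha)-N)^{-1/\alpha}$. Then $R_v\ge l_v$, and $R_v$ increases with $l_v$. Condition (1) becomes

$$\sum_{u\in S\setminus\{v\}}\big(R_v/d(s_u,r_v)\big)^\alpha\le1.$$

For all $u,v$, including $u=v$, define

$$D(u,v)=\max\{d(s_u,s_v),R_u,R_v\},\qquad A(v,u)=\big(R_v/D(v,u)\big)^\alpha .$$

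The function $D$ is symmetric and satisfies the triangle inequality. Also $0<A(v,u)\le A(v,v)=1$. Call $S$ *$M$-bounded* if $A(v,S)\le M$ for all $v\in S$. Subsets of $M$-bounded sets are $M$-bounded.

**Lemma 5.** Feasible sets are $(1+2^\alpha)$-bounded. Conversely, if $A(v,S\setminus\{v\})\le2^{-\alpha}$ for all $v\in S$, then $S$ is feasible.

*Proof.* The first claim follows from $d(s_u,r_v)\le2D(u,v)$. For the second, distinct $u,v\in S$ satisfy $D(u,v)\ge2\max\{R_u,R_v\}$. Hence $D(u,v)=d(s_u,s_v)$ and $d(s_u,r_v)\ge D(u,v)/2$. ∎

### 3.2 Pruning and domination

The next lemma adapts the Ptolemy inequality and the weak maximum principle from potential theory [FNV14, GV17]. Its averaging and nearest-point steps also resemble the proof of $C$-independence in [AM11].

**Lemma 6.** Let $S$ be $M$-bounded, let $\kappa=4^{\alpha+1}M$, and let $v\in V$.

**(Pruning.)** For $0<\varepsilon<1$, one can compute $Z\subseteq S$ with $A(v,S\setminus Z)\le\varepsilon A(v,S)$ and

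$$\sum_{z\in Z}A(v,z)A(z,y)\le\frac{\kappa}{4\varepsilon}A(v,y)\qquad\text{for all }y\in V.\tag{2}$$

**(Domination.)** If $Y\subseteq V$ and $A(z,Y)\ge\lambda$ for all $z\in S$, then $\lambda A(v,S)\le\kappa A(v,Y)$.

*Proof.* Any four links satisfy

$$D(z,z')D(v,y)\le4\max\{D(z,y)D(v,z'),\ D(z',y)D(v,z)\}.\tag{3}$$

Indeed, by symmetry we may assume that $D(z,y)$ is the smallest of the four distances on the right. Then $D(z,z')\le2D(z',y)$ and $D(v,y)\le2D(v,z)$.

Assume $S\neq\emptyset$, and put

$$q(z,y)=\frac{A(v,z)A(z,y)}{A(v,y)}=\Big(\frac{R_z\,D(v,y)}{D(v,z)\,D(z,y)}\Big)^\alpha .$$

Let $Z$ consist of those $y\in S$ with $\sum_{z\in S}q(z,y)\le M/\varepsilon$. We have

$$\sum_{y\in S}A(v,y)\sum_{z\in S}q(z,y)=\sum_{z\in S}A(v,z)A(z,S)\le MA(v,S).$$

So Markov's inequality gives $A(v,S\setminus Z)\le\varepsilon A(v,S)$.

Given any $y\in V$, choose $z'\in Z$ minimizing $D(z',y)/D(v,z')$. For each $z\in Z$, the maximum in (3) is then its first term, so $q(z,y)\le4^\alpha q(z,z')$. Summing over $z\in Z$ proves (2).

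For domination, take $\varepsilon=1/2$ and sum (2) over $y\in Y$. ∎

### 3.3 A certificate from layers

**Theorem 7.** Let $M\ge1$ and $0<\eta\le1$. Let $S_1,\dots,S_m$ be disjoint nonempty $M$-bounded sets such that

$$A(v,S_i)\ge\eta\qquad\text{whenever }v\in S_j\text{ and }i\le j.\tag{4}$$

One can compute in polynomial time a vector $w\ge0$ with $w(\sigma)\le1$ for every $M$-bounded $\sigma$, and with $w(V)=\Omega(m)$. The implied constant depends only on $\alpha$, $M$ and $\eta$.

*Proof.* With $\kappa$ as in Lemma 6, set

$$\Lambda=3\kappa,\qquad W=\frac{8\kappa M}\eta,\qquad \varepsilon=\frac{\eta^2}{4\kappa\Lambda},\qquad \theta=\frac{\eta}{6(1+\kappa/(4\varepsilon))},\qquad c=\frac{\theta\eta}{2\Lambda}.$$

By induction on $j$, we construct for each $v\in S_j$ a vector $w_v$ such that

1. $0\le w_v(y)\le A(v,y)$ for all $y$;
2. $w_v(\sigma)\le W$ for all $M$-bounded $\sigma$;
3. $w_v(V)\ge cj$.

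Then $w_v/W$, for any $v\in S_m$, proves the theorem.

Fix $v\in S_j$. Let $i<j$ be the largest index with $A(v,S_i)\ge\Lambda$, or $i=0$ if there is none. There are $t=j-1-i$ layers strictly between $i$ and $j$, and each such layer $S_h$ has $\eta\le A(v,S_h)<\Lambda$. We build a vector $f$ that has slack in property 1, and a vector $g$ that gains from these $t$ layers. We then mix the two.

**The vector $f$.** If $i=0$, put $f=0$. Otherwise prune $S_i$ at $v$ with parameter $1/2$, obtaining $Z_0$, and put

$$f=\frac1{A(v,Z_0)}\sum_{z\in Z_0}A(v,z)\,w_z .$$

This is a convex combination of earlier vectors. So $f$ has property 2, and $f(V)\ge ci$. Since $A(v,Z_0)\ge\Lambda/2$, inequality (2) gives $f\le A(v,\cdot)/3$.

**The vector $g$.** We construct $g\ge0$ with property 2 and with

$$g\le\frac{A(v,\cdot)}{3\theta},\qquad g(V)\ge ci+\frac{t\eta}{2\Lambda}.\tag{5}$$

If $t=0$, take $g=f$. Otherwise prune $S_{i+1}$ at $v$ with parameter $\varepsilon$, obtaining $Z$. Then $a=A(v,Z)$ lies in $[\eta/2,\Lambda]$. Define

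$$Y=\{y\in S_{i+1}\cup\dots\cup S_{j-1}:A(y,Z)\ge\eta/2\},$$

$$g=\frac1a\Big(\sum_{z\in Z}A(v,z)\,w_z+A(v,\cdot)\mathbf 1_Y\Big).$$

The first bound in (5) follows from (2) and the choice of $\theta$.

For the second bound, let $i<h<j$. By (4), each $y\in S_h\setminus Y$ has $A(y,S_{i+1}\setminus Z)\ge\eta/2$. Domination gives

$$A(v,S_h\setminus Y)\le\frac{2\kappa}\eta A(v,S_{i+1}\setminus Z)\le\frac{2\kappa\varepsilon\Lambda}\eta=\frac\eta2 .$$

Hence $A(v,Y)\ge t\eta/2$, and the second bound follows.

It remains to check property 2 for $g$. The point is that a set can collect weight from $Y$ only if it collects little from many of the vectors $w_z$. Let $\sigma$ be $M$-bounded, and put

$$Z^+=\{z\in Z:A(z,\sigma)>W/2\},\qquad Z^-=Z\setminus Z^+.$$

Apply domination to the set $Z^+$, evaluated at a link $y\in\sigma$. This gives

$$A(y,Z^+)\le\frac{2\kappa}W A(y,\sigma)\le\frac\eta4 .$$

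So every $y\in\sigma\cap Y$ has $A(y,Z^-)\ge\eta/4$. Now apply domination to the set $\sigma\cap Y$, evaluated at $v$:

$$A(v,\sigma\cap Y)\le\frac{4\kappa}\eta A(v,Z^-)\le\frac W2A(v,Z^-).$$

We have $w_z(\sigma)\le W/2$ for $z\in Z^-$ by property 1, and $w_z(\sigma)\le W$ for $z\in Z^+$ by property 2. Therefore

$$a\,g(\sigma)\le WA(v,Z^+)+\tfrac W2A(v,Z^-)+\tfrac W2A(v,Z^-)=Wa.$$

**Mixing.** Put

$$w_v=(1-\theta)f+\theta g+\tfrac13\mathbf 1_{\{v\}}.$$

Each of the three terms is at most $A(v,\cdot)/3$, which gives property 1. If $v\notin\sigma$, property 2 follows by convexity. If $v\in\sigma$, property 1 gives $w_v(\sigma)\le M\le W$. Finally, $w_v(V)\ge ci+ct+\frac13\ge cj$.

The recursion is a triangular linear system with explicit coefficients, so it can be solved in polynomial time. ∎

### 3.4 Finding the layers

**Lemma 8.** There is $\eta=\eta(\alpha)\in(0,1]$ such that, given $U\subseteq V$, one can compute a $3$-bounded $S\subseteq U$ with $A(v,S)\ge\eta$ for every $v\in U$.

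*Proof.* Start with $F=S=\emptyset$ and make two passes.

- Scan $U$ in increasing order, adding $v$ to $F$ if $A(v,F)<1$.
- Scan $F$ in decreasing order, adding $v$ to $S$ if $A(v,S)<1$.

Then $S$ is $3$-bounded, and $A(z,S)\ge1$ for all $z\in F$.

Let $v\in U\setminus F$. Choose $X\subseteq F$, consisting of links that precede $v$, with $1\le A(v,X)\le2$. For $z<y$ in $X$, we have $R_z\le\min\{R_v,R_y\}$ and $D(v,y)\le2\max\{D(v,z),D(z,y)\}$. Hence

$$A(v,z)A(z,y)\le2^\alpha A(v,y)\big(A(v,z)+A(y,z)\big).$$

For fixed $y$, the bracket sums to at most $3$ over $z<y$. Also $\sum_{y\in X,\,y\le z}A(z,y)\le2$ for each $z\in X$. Thus

$$\sum_{z\in X}A(v,z)A(z,X)\le(2+3\cdot2^\alpha)A(v,X).$$

Let $M'=4+6\cdot2^\alpha$ and $X'=\{z\in X:A(z,X)\le M'\}$. The set $X'$ is $M'$-bounded, and $A(v,X')\ge1/2$ by Markov's inequality. Since $A(z,S)\ge1$ on $X'$, domination gives $1/2\le4^{\alpha+1}M'A(v,S)$. ∎

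**Proof of Theorem 2 for uniform power.** Apply Lemma 8 repeatedly to the links not yet selected. This gives layers $S_1,\dots,S_m$ satisfying (4). Theorem 7 with $M=2+2^\alpha$, together with Lemma 5, yields a certificate of value $\Omega(m)$. Return it if its value is at least $T$.

Otherwise $m=O(T)$. Apply Lemma 4 to the off-diagonal part of $A$ on each layer, with $k=\lceil8\cdot2^\alpha\rceil$. By Lemma 5, this gives $O(T)$ feasible sets. Identical copies have $A(u,v)=1$, so they are separated. ∎

**Corollary 9.** In the plane with $\alpha>2$, repeated application of the greedy algorithm of [HW09, GHW14] is an $O(1)$-approximation for uniform-power scheduling.

*Proof.* That algorithm scans the remaining links in increasing order. It adds $v$ to the current slot $S$ if $\sum_{u\in S}(R_v/d(s_u,r_v))^\alpha\le\gamma$, for a specified constant $\gamma=\gamma(\alpha,\beta)>0$. Its slots are feasible [GHW14, Theorem 5.3].

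For $u<v$ we have $A(v,u)\ge2^{-\alpha}\min\{1,(R_v/d(s_u,r_v))^\alpha\}$. So the slots satisfy (4) with $\eta=2^{-\alpha}\min\{1,\gamma\}$, and Theorem 7 applies. ∎

This is consistent with the first-fit lower bound in [HT15b, Theorem 1]. For uniform power, that bound compares with an optimum that may use power control.

## 4. Power control

We first characterize feasibility, up to constant factors, by a spectral condition and a near-field condition. This extends to all metrics the role of Kesselheim's criterion [K11], shown to be necessary in fading metrics in [HT15a]. A linear program then decides which nearby pairs to separate. Its decisions depend on the whole instance, so the conflict-graph lower bound does not apply.

### 4.1 Sparse sets

Put $\mu_v=l_v^\alpha$. Let $G(v,u)=\mu_u/d(s_u,r_v)^\alpha$ for $u\ne v$, and $G(v,v)=0$. With $p_v=P_v/\mu_v$, condition (1) reads $p\ge\beta(N\mathbf 1+G_Sp)$. This has two consequences.

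- If $S$ is feasible, then $G_Sp\le p$ for some $p>0$.
- If $G_S$ has spectral radius below $1/\beta$, then $S$ is feasible, with $p=\beta(N+1)(I-\beta G_S)^{-1}\mathbf 1$.

In this section, define

$$D(u,v)=\max\{d(s_u,s_v),l_u,l_v\},\qquad B(u,v)=\frac{\sqrt{\mu_u\mu_v}}{D(u,v)^\alpha}.$$

Again $D$ satisfies the triangle inequality. The matrix $B$ is symmetric with unit diagonal. In computations, a diagonal rescaling removes the square roots.

For a point $x$, let $e(x,u)=\min\{d(x,s_u),d(x,r_u)\}$. Say that $u$ *covers* $v$ if $v<u$ and $e(s_v,u)\le l_u$. Define

$$\Gamma(u,v)=\min\big\{1,\ (l_v/e(s_v,u))^\alpha\big\}\quad\text{if $u$ covers $v$},$$

and $\Gamma(u,v)=0$ otherwise.

Let $\varepsilon\le200^{-\alpha}$ be a positive constant, to be fixed in Lemma 12. Call $S$ *sparse* if

$$\|B_S-I\|\le\varepsilon\qquad\text{and}\qquad\Gamma(u,S)\le\varepsilon\ \text{ for all }u\in S.$$

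In a sparse set,

$$e(s_v,u)\ge100\,l_v\qquad\text{whenever }v<u.\tag{6}$$

If $u$ covers $v$, this follows from $\Gamma(u,v)\le\varepsilon$. Otherwise $D(u,v)\le2e(s_v,u)$, while $B(u,v)\le\varepsilon$ gives $D(u,v)\ge200\,l_v$.

**Lemma 10.** Suppose $\|B_U\|<b$, and let $H\ge0$ be a matrix on $U$ with zero diagonal and row sums at most $b$. One can partition $U$ in polynomial time into $\lceil8b/\varepsilon\rceil$ classes $S$, each with $\|B_S-I\|\le\varepsilon$ and $H(u,S)\le\varepsilon$ for $u\in S$.

*Proof.* The vector $h=(bI-B_U)^{-1}\sqrt\mu$ is positive and satisfies $B_Uh\le bh$. Apply Lemma 4 to the matrix with off-diagonal entries $H(u,v)+B(u,v)h_v/h_u$. In each class, the symmetric matrix $B_S-I$ is similar to a nonnegative matrix with row sums at most $\varepsilon$. ∎

**Lemma 11.** Every feasible set $\sigma$ is a union of at most $k_0=\lceil8(2+4^\alpha)/\varepsilon\rceil$ sparse sets.

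*Proof.* The matrix $B_\sigma-I$ is similar to the matrix with off-diagonal entries $\mu_u/D(v,u)^\alpha\le2^\alpha G(v,u)$. Hence $\|B_\sigma\|\le1+2^\alpha$.

Suppose $u$ covers $v$, and let $e'=\max\{e(s_v,u),l_v\}$. Then $d(s_v,r_u)\le2l_u$ and $d(s_u,r_v)\le3l_u$. Moreover, either $d(s_v,r_u)\le e'$ or $d(s_u,r_v)\le2e'$. So the product of these two distances is at most $4e'l_u$, which gives

$$\Gamma(u,v)\le4^\alpha G(u,v)G(v,u).$$

Since $G_\sigma^2p\le p$, the diagonal entries of $G_\sigma^2$ are at most $1$. Thus $\Gamma(u,\sigma)\le4^\alpha$ for $u\in\sigma$. Apply Lemma 10 with $H=\Gamma_\sigma$. ∎

**Lemma 12.** If $\varepsilon=\varepsilon(\alpha,\beta)$ is small enough, every sparse set $S$ is feasible.

*Proof.* We find a diagonal rescaling of $G_S$ with norm $O(\sqrt\varepsilon)$. All links in this proof belong to $S$. The symbols $\lesssim$ and $\asymp$ hide absolute constants.

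**Step 1: the rescaling.** Define

$$\psi_u(x)=\frac{\min\{d(x,s_u),l_u\}}{\min\{d(x,r_u),l_u\}},\qquad\varphi(v)=\prod_{u>v}\psi_u(s_v).$$

Note that $\psi_u(x)=1$ if $e(x,u)\ge l_u$. By (6), $\varphi(v)$ is positive and finite.

We claim that if $\delta>0$, $d(x,y)\le\delta$, and $e(x,u)\ge2\delta$ for all $u$ in a set $U\subseteq S$, then

$$\prod_{u\in U}\psi_u(x)\asymp\prod_{u\in U}\psi_u(y).\tag{7}$$

Links with $e(x,u)\ge2l_u$ contribute $1$ to both sides. For any two remaining links $u<u'$, (6) gives $e(x,u')\ge99l_u-e(x,u)\ge2e(x,u)$. Each link satisfies $|\log\psi_u(x)-\log\psi_u(y)|\le4\delta/e(x,u)$. Over the remaining links these bounds sum to at most $4$, proving (7).

**Step 2: parents.** Let $\pi(v)$ be the first link of $S$, in the order $<$, that covers $v$. Put $e_v=e(s_v,\pi(v))$. If no link covers $v$, put $e_v=\infty$.

Let $u=\pi(v)$. For $u'>u$, (6) gives $e(s_v,u')\ge98l_u>e_v$. Hence

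$$e(s_v,u')\ge e_v\qquad\text{for every $u'$ that covers $v$}.\tag{8}$$

Put $a_v=d(s_v,s_u)$ and $b_v=d(s_v,r_u)$. The smaller of these is $e_v\ge100l_v$, and the larger is at most $2l_u$. Apply (7) with $x=s_u$, $y=s_v$, $\delta=2l_u$ and $U=\{u':u'>u\}$. We obtain

$$\varphi(v)\asymp\frac{a_v}{b_v}\varphi(u),\qquad a_vb_v\le2e_vl_u.\tag{9}$$

**Step 3: reducing pairs.** For all $v,w$, define

$$m(v,w)=\frac{l_vl_w}{d(r_v,s_w)^2}\cdot\frac{\varphi(v)}{\varphi(w)}.$$

Then $m(v,v)=1$. The matrix $\tilde G$ with zero diagonal and off-diagonal entries $m(v,w)^{\alpha/2}$ is diagonally similar to $G_S$. Fix $v\ne w$ and put $\delta=d(r_v,s_w)>0$. At least one of the following cases applies.

*Case 1: $e_v\le10\delta$.* Let $u=\pi(v)$. Then $d(r_u,s_w)\le b_v+l_v+\delta\le21\,b_v\delta/e_v$. By (9),

$$\frac{m(v,w)}{m(u,w)}\lesssim\frac{l_v}{l_u}\cdot\frac{a_v}{b_v}\cdot\frac{b_v^2}{e_v^2}\lesssim\frac{l_v}{e_v}.$$

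*Case 2: $e_w\le10\delta$.* Let $u=\pi(w)$. Then $d(r_v,s_u)\le\delta+a_w\le11\,a_w\delta/e_w$. By (9),

$$\frac{m(v,w)}{m(v,u)}\lesssim\frac{l_w}{l_u}\cdot\frac{b_w}{a_w}\cdot\frac{a_w^2}{e_w^2}\lesssim\frac{l_w}{e_w}.$$

*Case 3: $e_v,e_w>10\delta$.* If $v<w$, then $l_v\le\delta$ by (6), so $e(s_v,w)\le2\delta$. By (8), $w$ does not cover $v$, so $l_w<2\delta$. If $w<v$, then $e(s_w,v)\le\delta$. By (8), $v$ does not cover $w$, so $l_v<\delta$. Either way, $D(v,w)\le2\delta$.

Let $U$ be the set of links that cover $v$ or $w$. By (8), each $u\in U$ has $l_u>10\delta$ and $e(s_v,u)>8\delta$. In particular, $u$ follows both $v$ and $w$. Thus $\varphi(v)=\prod_{u\in U}\psi_u(s_v)$ and $\varphi(w)=\prod_{u\in U}\psi_u(s_w)$. These are comparable by (7), so

$$m(v,w)\lesssim l_vl_w/D(v,w)^2.$$

**Step 4: the norm bound.** Let $K=K(\alpha)$ be a sufficiently large constant. Define a matrix $Q$ by $Q(v,\pi(v))=K(l_v/e_v)^{\alpha/2}$, with all other entries zero. Each row has at most one nonzero entry, so $Q^{\mathsf T}Q$ is diagonal. Its entry at $u$ is at most $K^2\Gamma(u,S)$. Therefore $\|Q\|\le K\sqrt\varepsilon$.

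Starting from $v\ne w$, use Cases 1 and 2 repeatedly to replace a link by its parent. Stop when the two links coincide or Case 3 applies. This terminates, because parents come later in the order. The final pair satisfies $m(v',w')^{\alpha/2}\le KB(v',w')$. Hence, entrywise,

$$0\le\tilde G\le K(B_S-I)+K\sum_{\substack{i,j\ge0\\ i+j\ge1}}Q^iB_S(Q^{\mathsf T})^j .$$

For small $\varepsilon$, it follows that

$$\|\tilde G\|\le K\varepsilon+2K\big((1-K\sqrt\varepsilon)^{-2}-1\big)<1/\beta.\qquad∎$$

Fix such an $\varepsilon$. A *sparse certificate* is a vector $w\ge0$ with $w(S)\le1$ for all sparse $S$. By Lemma 11, $w/k_0$ is then a certificate.

### 4.2 The spectral condition

**Lemma 13.** If $\|B\|\ge T$, one can compute a sparse certificate with $w(V)\ge T/(2\cdot4^\alpha)$.

*Proof.* The matrix $B$ need not be positive semidefinite. We first show that it still satisfies

$$(x^{\mathsf T}By)^2\le4^\alpha(x^{\mathsf T}Bx)(y^{\mathsf T}By)\qquad\text{for all }x,y\ge0.\tag{10}$$

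Put $\xi_u=\sqrt{\mu_u}\,x_u$ and $\nu_v=\sqrt{\mu_v}\,y_v$. For $t>0$, let $E_t(\xi,\nu)=\sum_{D(u,v)\le t}\xi_u\nu_v$. Let $a_v=\xi(\{u:D(u,v)\le t\})$ and $b_u=\nu(\{v:D(u,v)\le t\})$. Summing over pairs with $D(u,v)\le t$ and $\xi_u\nu_v>0$, we get

$$2E_t(\xi,\nu)\le\sum\xi_u\nu_v\Big(\frac{a_v}{b_u}+\frac{b_u}{a_v}\Big)\le E_{2t}(\xi,\xi)+E_{2t}(\nu,\nu).$$

The second step uses $a_v\le\xi(\{u':D(u,u')\le2t\})$ and the symmetric bound on $b_u$. Integrating against $\alpha t^{-\alpha-1}dt$ gives $2x^{\mathsf T}By\le2^\alpha(x^{\mathsf T}Bx+y^{\mathsf T}By)$. Rescaling $x$ yields (10).

Since $\|B\|\ge T$ and $B\geq 0$ entrywise, $TI-B$ is not positive definite. Symmetric Gaussian elimination finds $y\ne0$ with $y^{\mathsf T}By\ge T\|y\|^2$. Taking absolute values, we may assume $y\ge0$. Put

$$w(v)=\frac{(By)_v^2}{2\cdot4^\alpha\,y^{\mathsf T}By}.$$

By Cauchy–Schwarz, $\|By\|^2\ge T\,y^{\mathsf T}By$, which gives the bound on $w(V)$.

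For sparse $S$, let $x$ equal $By$ on $S$ and $0$ elsewhere. By (10),

$$\|x\|^4=(x^{\mathsf T}By)^2\le4^\alpha\cdot2\|x\|^2\cdot y^{\mathsf T}By.$$

Hence $w(S)\le1$. ∎

### 4.3 The near-field condition

A link can be covered by many links of a sparse set. The next lemma shows that all but the first of them are shielded.

**Lemma 14.** Suppose $\|B\|\le T$, and let $S$ be sparse. For $v\in V$, let $\pi(v)$ be the first link of $S$ that covers $v$, if there is one. Then for each $u\in S$,

$$\sum_{v\in V:\ \pi(v)\ne u}\Gamma(u,v)\le C_1T,\qquad\text{where }C_1=12^\alpha(1+2\cdot6^\alpha).$$

*Proof.* Let $X$ be a set of links of length at most $L$ whose senders lie within $3L$ of one point. Then $D\le6L$ on $X$. Testing $B_X$ on the vector $\sqrt\mu$ gives

$$\mu(X)\le(6L)^\alpha\|B_X\|.\tag{11}$$

Suppose $u$ covers $v$ and $z=\pi(v)\ne u$. Then $z<u$, and (6) gives $d(s_v,s_z)\le2l_z\le e(s_z,u)/50$. Hence $e(s_z,u)\le2e(s_v,u)\le2l_u$.

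By (11), the links covered by $z$ have total $\mu$-weight at most $6^\alpha T\mu_z$. The sum in the lemma is therefore at most

$$12^\alpha T\sum_{z\in S,\ z<u,\ e(s_z,u)\le2l_u}\frac{\mu_z}{e(s_z,u)^\alpha}.$$

The terms with $e(s_z,u)\le l_u$ add up to $\Gamma(u,S)\le1$. The other terms add up to at most $2\cdot6^\alpha$, by (11) with $L=l_u$ and $\|B_S\|\le2$. ∎

**Proof of Theorem 2 for power control.** It suffices to produce either $O(T)$ sparse sets or a sparse certificate of value $\Omega(T)$. Lemmas 11 and 12 then give the theorem, after multiplying $T$ by a constant. By (6), a sparse set contains no two identical copies.

If $\|B\|\ge T$, use Lemma 13. Otherwise consider the following linear program. It has a variable $z_{uv}\in[0,1]$ for each pair in which $u$ covers $v$.

$$\sum_uz_{uv}\le T\quad\text{for all }v,\qquad\qquad\sum_v(1-z_{uv})\Gamma(u,v)\le C_1T\quad\text{for all }u.$$

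*If the program is feasible,* define a matrix $H$ from a solution:

- if $z_{uv}\ge1/2$, put $H(v,u)=1$;
- if $z_{uv}<1/2$, put $H(u,v)=\Gamma(u,v)$.

All other entries are zero. The row sums of $H$ are at most $2T+2C_1T$, so Lemma 10 gives $O(T)$ classes. Since $\varepsilon<1$, no class contains a pair with $z_{uv}\ge1/2$. Hence $H$ agrees with $\Gamma$ on each class, and each class is sparse.

*If the program is infeasible,* linear programming duality yields vectors $a,b\ge0$ with

$$\sum_{u,v}\min\{a_v,\ b_u\Gamma(u,v)\}>T\,a(V)+C_1T\,b(V).$$

In particular, $a(V)>0$. Put

$$w(u)=\frac1{a(V)}\max\Big\{0,\ \sum_v\min\{a_v,\ b_u\Gamma(u,v)\}-C_1Tb_u\Big\}.$$

Then $w(V)>T$. If $S$ is sparse and $u\in S$, Lemma 14 gives $w(u)\le\sum_{v:\pi(v)=u}a_v/a(V)$. Summing over $u\in S$ gives $w(S)\le1$. ∎

## 5. Proofs of Theorems 1 and 3

**Scheduling.** Run Theorem 2 for $T=1,2,\dots$ until outcome (a) occurs. At that point $T-1\le\mathrm{OPT}$, so the schedule has at most $2C\cdot\mathrm{OPT}$ slots. The same bound holds with the fractional optimum in place of $\mathrm{OPT}$.

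The other two results use Theorem 2 as an approximate separation oracle inside a gradient method, in the spirit of [Z03, KKL09]. Let $\Pi$ denote coordinatewise projection onto $[0,1]^V$. It does not increase the distance to any point of that cube.

**Lemma 15 (rounding).** Let $L=3Cn$. Given $x\in[0,1]^V$, one can compute in polynomial time a point $x'\in[0,1]^V$ and a list of $L$ feasible sets such that

- each link $v$ lies in at least $\max\{1,nx'_v\}$ of the sets, and
- $\|x'-\mathbf 1_\sigma\|\le\|x-\mathbf 1_\sigma\|$ for every feasible $\sigma$.

*Proof.* Make $k_v=\lfloor nx_v\rfloor+1$ copies of each link $v$, and apply Theorem 2 with $T=3n$. In outcome (a), return the current point and the schedule, padded with empty sets.

In outcome (b), let $\bar w_v$ be the average weight of the copies of $v$. Choosing one random copy of each link shows that $\bar w(\sigma)\le1$ for every feasible $\sigma$. In particular, $\bar w_v\le1$. From $\sum_vk_v\bar w_v\ge3n$ we get $\bar w\cdot x\ge2$.

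Replace $x$ by $\Pi(x-\bar w/n)$ and repeat. Each update reduces $\|x-\mathbf 1_\sigma\|^2$ by at least $2/n-1/n$, for every feasible $\sigma$. Taking $\sigma=\emptyset$ shows that there are at most $n^2$ updates. ∎

**Weighted capacity.** Scale the weights $c_v\ge0$ so that the largest is $1$. Then $\mathrm{OPT}\ge1$. Start with $x=0$ and repeat the following $4n^2+1$ times: replace $x$ by its rounding, record the list, and replace $x$ by $\Pi(x+c/(2n))$.

Whenever the rounded point has $c\cdot x<\mathrm{OPT}/2$, the next update reduces the squared distance to an optimal indicator vector by at least $1/(4n)$. This squared distance starts at no more than $n$. So some rounded point has $c\cdot x\ge\mathrm{OPT}/2$. The heaviest set in its list has weight at least $n(c\cdot x)/L\ge\mathrm{OPT}/(6C)$. This completes the proof of Theorem 1. ∎

**Jamming.** Start from $x=0$. In step $t$, round the current point to $x_t$, and activate a uniformly random set $S_t$ from the list. Link $v$ is active with a known probability $p_{t,v}\ge\max\{1/L,\ x_{t,v}/(3C)\}$.

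Let $c_t$ be the indicator vector of the unjammed links. Put $\hat c_{t,v}=1/p_{t,v}$ if $v\in S_t\setminus J_t$, and $\hat c_{t,v}=0$ otherwise. Conditioned on the past and on $J_t$, we have $\mathbb E\,\hat c_t=c_t$ and $\mathbb E\|\hat c_t\|^2\le nL$.

Move to $\Pi(x_t+\zeta\hat c_t)$, where $\zeta=1/\lceil\sqrt{L\tau}\,\rceil$. For every feasible $\sigma$,

$$\|x_{t+1}-\mathbf 1_\sigma\|^2\le\|x_t-\mathbf 1_\sigma\|^2-2\zeta\,\hat c_t\cdot(\mathbf 1_\sigma-x_t)+\zeta^2\|\hat c_t\|^2 .$$

Summing and taking expectations gives

$$\mathbb E\sum_tc_t\cdot(\mathbf 1_\sigma-x_t)\le\frac n{2\zeta}+\frac{\zeta nL\tau}2=O(n^{3/2}\sqrt\tau).$$

The conditional expected throughput in step $t$ is $c_t\cdot p_t\ge c_t\cdot x_t/(3C)$. Theorem 3 follows. ∎

## 6. What remains open

Our constants are large, and our algorithms are centralized. The results do not cover other fixed power assignments, such as mean power, or power control with an upper limit on the power.

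## References

- [AM11] E. I. Ásgeirsson, P. Mitra. On a game theoretic approach to capacity maximization in wireless networks. INFOCOM 2011. arXiv:1008.1556.
- [BH15] J. Bang-Jensen, M. M. Halldórsson. Vertex coloring edge-weighted digraphs. *Inform. Process. Lett.*, 2015.
- [BHKW88] K. Berman, H. Halpern, V. Kaftal, G. Weiss. Matrix norm inequalities and the relative Dixmier property. *Integral Equations Operator Theory*, 1988.
- [DHK13] J. Dams, M. Hoefer, T. Kesselheim. Jamming-resistant learning in wireless networks. arXiv:1307.5290.
- [FNV14] M. Frazier, F. Nazarov, I. Verbitsky. Global estimates for kernels of Neumann series and Green's functions. arXiv:1403.3945.
- [GHW14] O. Goussevskaia, M. M. Halldórsson, R. Wattenhofer. Algorithms for wireless capacity. *IEEE/ACM Trans. Netw.*, 2014. arXiv:1203.0536.
- [GOW07] O. Goussevskaia, Y. A. Oswald, R. Wattenhofer. Complexity in geometric SINR. MobiHoc 2007.
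- [GV17] A. Grigor'yan, I. Verbitsky. Pointwise estimates of solutions to nonlinear equations for nonlocal operators. arXiv:1707.09596.
- [HM11] M. M. Halldórsson, P. Mitra. Wireless capacity with oblivious power in general metrics. SODA 2011. arXiv:1010.4249.
- [HM12] M. M. Halldórsson, P. Mitra. Wireless capacity and admission control in cognitive radio. INFOCOM 2012. arXiv:1111.5200.
- [HT15a] M. M. Halldórsson, T. Tonoyan. How well can graphs represent wireless interference? STOC 2015. arXiv:1411.1263. Extended treatment in arXiv:1806.10964.
- [HT15b] M. M. Halldórsson, T. Tonoyan. The price of local power control in wireless scheduling. arXiv:1502.05279.
- [HW09] M. M. Halldórsson, R. Wattenhofer. Wireless communication is in APX. ICALP 2009.
- [K11] T. Kesselheim. A constant-factor approximation for wireless capacity maximization with power control in the SINR model. SODA 2011. arXiv:1007.1611.
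- [K12] T. Kesselheim. Approximation algorithms for wireless link scheduling with flexible data rates. ESA 2012. arXiv:1205.1331.
- [KKL09] S. Kakade, A. T. Kalai, K. Ligett. Playing games with approximation algorithms. *SIAM J. Comput.*, 2009.
- [MWZ06] T. Moscibroda, R. Wattenhofer, A. Zollinger. Topology control meets SINR: the scheduling complexity of arbitrary topologies. MobiHoc 2006.
- [T11] T. Tonoyan. On the problem of wireless scheduling with linear power levels. arXiv:1107.4981.
- [Z03] M. Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. ICML 2003.
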